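# Dynamic Planar Convex Hulls with Optimal Line-Intersection and Linear-Programming Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a planar point set under arbitrary insertions and deletions in O(log n) amortized time, so that the intersection of its convex hull with any query line can be found in O(log n) worst-case time. The structure is deterministic and uses linear space. Previously, logarithmic query time required O(log² n) time per update, and the best trade-off was superlogarithmic for both operations. The same structure solves dynamic two-dimensional linear programming with O(log n) amortized update time and O(log n) expected query time.

## 1. Introduction

Let P be a planar set of n points, subject to insertions and deletions. Brodal and Jacob [6, 15] achieved optimal O(log n) update and query time for extreme-point and tangent queries. These queries are *decomposable*: the answer for a union follows from the answers for its parts.

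The basic query that is not decomposable is *line intersection*: find the edges of conv(P) crossed by a given line. It includes bridge finding, and its dual is linear programming over an envelope of lines. Whether logarithmic bounds are possible for it has been open since Chan's work [7].

| Structure | Update | Line intersection |
|---|---|---|
| Overmars and van Leeuwen [17] | O(log² n) | O(log n) |
| Chan [7] | O(log^{3/2} n) amortized | O(log^{3/2} n) |
| Chan [8], randomized | 2^{O(√(log log n · log log log n))} log n amortized | same bound, expected |
| **This paper** | **O(log n) amortized** | **O(log n) worst case** |

See [14, 15] for accounts of this history. Better bounds were known for restricted updates, such as sliding windows [18] and the ends of a simple path [4]. Bounded integer coordinates, a different model, are treated in [12].

We use the real RAM. As in [18], input points have distinct x-coordinates and no three are collinear. Input half-planes satisfy the dual assumption. Queries are arbitrary.

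**Theorem 1.** There is a deterministic O(n)-space structure that supports insertions and deletions of points in O(log n) amortized time, and the following queries in O(log n) worst-case time:

- Given a direction, find the extreme vertices of conv(P).
- Given a line ℓ, find ℓ ∩ conv(P) and the hull edges or vertices containing its endpoints.

**Theorem 2.** A set of n half-planes can be maintained deterministically in O(n) space and O(log n) amortized time per insertion or deletion. Given a linear objective, a Las Vegas query finds an optimal point, or reports infeasibility or unboundedness, in O(log n) expected time.

The bounds of Theorem 1 are optimal. If extreme-point queries take time q(n), then q(n) = Ω(log n) and insertions take Ω(log(n/q(n))) amortized time [15, Theorem 2]. Even with line queries alone, some operation must cost Ω(log n): n insertions and n vertical-line queries identify all hull vertices, which requires Ω(n log n) algebraic operations [1].

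### Approach

We share an amortization argument with Wang's sliding-window structure [18]. He separates the points by a vertical line and freezes the old part, so that it undergoes only deletions until the next rebuild. The hull is represented by the hulls of the parts and a bridge. Changes are paid for by monotonicity: a vertex that appears on the hull of a frozen set stays there until it is deleted.

We apply this monotonicity to O(log n / log log n) age classes. The hull of each class then changes so slowly that a sparse summary of all these hulls, the *skeleton*, can be kept in the Overmars–van Leeuwen structure within our budget. A line that does not cut the skeleton cuts off only a few short chains from each class. A query is solved on the skeleton and then corrected twice using those chains.

We borrow several other ideas.

- Age classes come from the logarithmic method [2, 7], and slabs of polylogarithmic size appear in [5].
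- The skeleton is a kind of weak ε-net for points in convex position [9].
- The correction rounds, and the reweighting in Section 6, are Clarkson's [10].
- Lemma 7 uses the saddlepoint algorithm of Bienstock et al. [3], in the form given in [11].
- Lemma 8 is in the spirit of finding extrema by threshold tests [13].

## 2. Preliminaries

Write U(X) for the upper hull of X. A *chain* is a sequence of consecutive vertices of a convex polygon, possibly a single point.

We store a chain in a leaf-oriented balanced tree whose nodes record their size and their first and last leaves. Splits and joins use path copying, so they preserve their arguments. Unreachable nodes are reclaimed by reference counting. The following standard operations take time logarithmic in the chain lengths [17]:

- splitting and joining;
- finding extreme vertices, or crossings with a line;
- adding a point to an upper hull;
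- finding the bridge of two upper hulls separated by a vertical line, and hence merging them.

We use three known results.

**Fact A** (Overmars and van Leeuwen [17]). The convex hull of m points can be maintained as two chains in O(log² m) time per update. With the representation above, O(m log m) space suffices.

**Fact B** (Jacob and Brodal [15, §3.2]; see also [6]). A collection of planar point sets can be maintained under the following operations.

- MakeSet(p) takes O(1) time.
- Join(X,Y) replaces X and Y by their union and lists its upper hull, in O(|X|+|Y|) amortized time.
- Delete(p) lists the sequence L of vertices replacing p on its set's upper hull, in O(1+|L|) amortized time.

The space is linear in the number of MakeSet operations.

**Fact C** (Mehlhorn and Näher [16]). One can store k sorted lists, of total size at most N, in linear space so that a key is located in all of them in O(log N + k log log N) time. An insertion or deletion, including the search for its position, takes O(log N) amortized time.

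### Epochs and parameters

An epoch starts with n points, which we insert into an empty structure, and lasts for ⌊n/2⌋ further updates. Put N = 2n. The epoch has at most N updates in all, and |P| = Θ(N) whenever a query is made. It therefore suffices to spend O(N log N) time and O(N) space on the updates of an epoch. We assume N exceeds a suitable constant, and otherwise use brute force.

Set

λ = ⌈log₂ N⌉, g = ⌈log₂ λ⌉, b = 2^g, σ = b³, h = ⌈(λ+1)/g⌉.

Then λ ≤ b < 2λ, g ≤ h ≤ λ, and **hg = O(λ)**. A chain is *small* if it has O(σ) vertices. An operation on small chains costs O(g).

## 3. Chunks and anchors

**Lemma 1.** Let v₁,…,v_m be a chain with m ≥ σ. Let a be the intersection of the diagonals v₁v_{1+σ/2} and v_{1+σ/4}v_{1+3σ/4}. After any σ/4 vertices are removed, a lies in the convex hull of the remaining vertices.

*Proof.* A closed half-plane containing a contains an endpoint of each diagonal. The vertices in a half-plane form a cyclic interval, so it contains one of the two arcs joining these endpoints. Each arc has more than σ/4 vertices. Thus every closed half-plane containing a contains a remaining vertex. ∎

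We call a the *anchor* of the chain.

A *chunked hull* stores an upper hull under two operations. In both, L is a possibly empty chain, given as a tree.

- Reset(L) replaces the whole hull by L.
- Replace(p,L) replaces the vertex p by L. The result must again be an upper hull.

We say that the operation *supplies* the vertices of L.

The hull is partitioned into consecutive *chunks*. To *cut* a chain with at least σ vertices, divide it into *full* chunks with sizes in [σ,2σ) and compute their anchors. A nonempty chain with fewer than σ vertices becomes one *short* chunk, without an anchor. Every new chunk has a counter equal to zero.

Reset cuts L. Replace splices L into the chunk containing p and adds 1+|L| to that chunk's counter. If the counter is now at least σ/4, we join the chunk to an adjacent chunk, if there is one, and cut the result anew. An anchor is discarded with its chunk.

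**Lemma 2.** Consider a family of at most h chunked hulls, with at most N vertices in total at any time. Suppose M operations supply V vertices altogether. The family can be maintained in linear space and O((M+V/σ)λ) total time, and O(V/σ) anchors are created.

Given a direction d, a procedure Near(d) returns, in O(λ) time, at most five small chunks from each hull, such that:

1. they contain all d-extreme vertices of each hull;
2. if an open half-plane H = {z : d·z > c} contains no anchor, they contain all hull vertices in H.

*Proof.* Between operations every counter is below σ/4, so each chunk has fewer than 9σ/4 vertices. A chunk loses at most σ/4 vertices during its life. Two adjacent full chunks therefore have at least 3σ/2 vertices together. By induction, a short chunk is always the only chunk of its hull. By Lemma 1, the anchor of a full chunk lies in the convex hull of that chunk's current vertices.

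A recut triggered by a counter value k ≥ σ/4 involves fewer than 2σ+k+9σ/4 ≤ 18k vertices. It thus creates at most 18k/σ full chunks. Counter increments sum to at most 2V, and Resets create at most V/σ full chunks. Hence O(V/σ) full chunks and at most M short ones are created.

For each hull, keep its chunks in a search tree by x-coordinate. Also keep the sorted list of slopes of the edges joining consecutive chunks, and store the family's lists by Fact C. Each operation, and each creation or destruction of a chunk, causes O(1) tree and list operations. This proves the time bound.

Near(d) returns the first and last chunk of each hull. If d points strictly upward, it also locates the slope perpendicular to d in all lists, in O(λ+hg) = O(λ) time. In each hull this identifies a chunk containing a d-extreme vertex. Near returns that chunk and its two neighbors. For other directions, the extreme vertices are endpoints of the hull. This proves (1).

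For (2), no full chunk lies entirely in H, since its anchor would then lie in H. If d points strictly upward, the vertices in H form an interval which, if nonempty, contains the extreme vertex. The interval cannot extend past either neighboring chunk. For other directions, the vertices in H form a prefix and a suffix, which cannot extend past the first and last chunks. ∎

## 4. Maintaining a few slowly changing hulls

We partition P into h levels and maintain the upper hull of each as a chunked hull.

### 4.1 Blocks and levels

Use the binary logarithmic method, with blocks B₀,…,B_λ. Suppose 2^j is the largest power of two dividing ν. The ν-th insertion joins the new point successively with B₀,…,B_{j−1} to form B_j, and leaves those lower blocks empty. A deletion just removes a point from its block. Thus |B_j| ≤ 2^j.

*Level* i, for 0 ≤ i < h, is

P_i = ⋃ { B_j : ig ≤ j < (i+1)g }.

Store each block as an x-sorted list and as a set of Fact B. Store its upper hull as a chunked hull, using the lists reported by Fact B. The blocks of one level form one family for Lemma 2. Their anchors will not be used.

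Forming B_j costs O(2^j), for a total of O(Nλ). A point belongs to at most λ+1 blocks during its life and is supplied to each block's hull at most once. There are O(N) chunked-hull operations. All of this therefore takes O(Nλ) time and O(N) space.

By Lemma 2(1), **an extreme vertex of P_i in any upward or horizontal direction can be found in O(λ) time.**

An insertion that forms a block of level i is a *batch* for level i. It moves the new point and all lower levels into level i. Level i has at most N/b^i batches. It is emptied whenever ν is a multiple of b^{i+1}, and receives fewer than b^{i+1} points between two such times. Summing over all batches, with i denoting the level of the batch,

Σ b^{i+1} ≤ hbN.  (1)

A *period* of a level runs from one of its batches until its next batch or emptying. During a period, the level undergoes only deletions.

Rebuilding U(P_i) point by point at every batch would be too expensive. We instead assemble it from vertically separated pieces.

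### 4.2 Slabs

**Lemma 3.** The upper hull of an initially empty set that receives at most σ insertions can be maintained as a chain in O(g) amortized time per insertion and O(λ) time per deletion. The space is linear in the number of insertions.

*Proof.* Put f = ⌈√λ⌉. Store the points in x-order at the leaves of a B-tree of degree Θ(f), keeping deleted points as marked leaves. Since σ = O(f⁶), the height is constant. Each node keeps its children in a binary search tree and stores the upper hull of its unmarked descendants.

An insertion adds one point to O(1) hulls, in O(g) time. A node's hull can be recomputed from its children by O(f) merges, in O(fg) = O(λ) time. A deletion does this at O(1) nodes. A node split does it twice, and there are O(1/f) splits per insertion, amortized. ∎

Partition each level by vertical lines into *slabs*, each stored by Lemma 3. An emptied level restarts with one slab. When a slab's structure has received σ insertions, divide the slab into two, each holding at most σ/2 live points, and build their structures by insertion.

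At least σ/2 new points enter a slab before it splits. Splitting therefore adds O(g) amortized time per arrival, and level i has at most 1+2b^{i+1}/σ slabs. By (1),

Σ_{batches} (number of slabs of the level after the batch) ≤ N + 2hbN/σ = O(N).  (2)

At a batch, scan the sorted list of the new block together with the list of slabs, and insert the points that are new to the level. The scans are paid for by block formation and by (2). A point enters each level at most once, so all slab insertions cost O(Nhg) = O(Nλ). A deletion affects one slab and costs O(λ).

### 4.3 Assembling a level's hull

Call an edge of U(P_i) *crossing* if its endpoints lie in different slabs.

**Lemma 4.** Given vertices u and w of U(P_i), with x_u ≤ x_w, the subchain from u to w can be constructed in O((1+k)λ) time, where k is its number of crossing edges.

*Proof.* If u and w lie in one slab, the required chain is a subchain of that slab's hull. Two splits produce it.

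Otherwise, let A and B be their slabs, and compute the bridge u′w′ of U(A) and U(B). Since u and w are also vertices of U(A∪B), we have x_u ≤ x_{u′} and x_{w′} ≤ x_w. Find a vertex z of U(P_i) that is extreme in the upward normal direction of this bridge.

If z is not strictly above the bridge line, then u′w′ is an edge of U(P_i). Join the part of U(A) from u to u′ with the part of U(B) from w′ to w.

Otherwise z ∉ A∪B. It cannot lie left of u, because u would then be strictly below the segment zw′. Symmetrically, it cannot lie right of w. So z lies in a slab strictly between A and B. Recurse on (u,z) and (z,w), and concatenate the results at z.

Every call costs O(λ), and the leaves of the recursion correspond to distinct crossing edges. ∎

At a batch, apply Lemma 4 to the leftmost and rightmost points of P_i, and Reset the level's chunked hull.

To delete p, first update its block and slab. If p was a vertex of U(P_i), let u and w be its former neighbors. Where a neighbor is missing, use the new leftmost or rightmost point instead. Apply Lemma 4, remove the former neighbors from the resulting chain, and Replace p by what remains. If the level has become empty, Reset its hull to the empty chain.

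Consider a period with D deletions and S slabs. Each crossing edge found is new to the period, and remains on the hull until one of its endpoints is deleted. A deletion destroys at most two edges, and fewer than S crossing edges exist at the end. Hence at most 2D+S crossing edges are found in the period. By (2), all uses of Lemma 4 cost O(Nλ).

Likewise, a point is supplied to its level's hull at most once per period. By (1), the total supply satisfies V ≤ hbN, so

V/σ ≤ hN/b² ≤ N/λ.  (3)

The h level hulls form one family for Lemma 2. It undergoes O(N) operations, costs O(Nλ) time, and creates only O(N/λ) anchors.

### 4.4 The skeleton

Keep a reflected copy of the whole construction for lower hulls. The *skeleton* R is the multiset of current anchors of all upper and lower level hulls. Maintain its convex hull by Fact A. By (3), this costs O(N/λ)·O(λ²) = O(Nλ).

Since |R| = O(N/σ), the skeleton takes O(N) space. Elsewhere, each inserted point occupies O(1) lists and trees. Every vertex of conv(P) is a vertex of the upper or lower hull of its own level. Applying Near to both families of level hulls gives the following.

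**Proposition 5.** In O(N) space and O(λ) amortized time per update, we can maintain a set R ⊂ conv(P) whose hull is stored as two chains. Given a direction d, Near(d) returns in O(λ) time O(h) small chains of points of P, such that:

1. they contain all d-extreme vertices of conv(P);
2. if H = {z : d·z > c} is disjoint from R, they contain every vertex of conv(P) in H.

In particular, extreme-point queries take O(λ+hg) = O(λ) time.

## 5. Line-intersection queries

Rotate and translate the coordinates, for this query only, so that the query line is the y-axis. Two extreme-point queries either answer the query or give points p₀,q₀ ∈ P strictly on opposite sides of the axis. In the latter case we find the upper intersection point. The lower one is symmetric.

Call a point *left* if x ≤ 0 and *right* otherwise. For a set W with points of both kinds, let β(W) be the line through the edge of U(W) that joins a left vertex to a right vertex. Our goal is β(P).

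Order lines y = sx+t lexicographically by (t,s). We use this observation:

> (∗) If p is left and q is right, then pq is the least line having neither p nor q strictly above it.

Indeed, any such line meets the y-axis no lower than pq does. If it meets the axis at the same point, q forces its slope to be at least that of pq.

Thus β(W) is the least line with no point of W above it. In particular, W′ ⊂ conv(W) implies β(W′) ≤ β(W).

### 5.1 Bridging many chains

For a set X, put φ_X(s) = max_{p∈X}(y_p − s·x_p). If X is left and Y is right, then φ_X is nondecreasing and φ_Y is strictly decreasing. They meet at a unique argument s, the slope of β(X∪Y), and their common value is its intercept.

If X is an upper hull, the breakpoints of φ_X are its edge slopes. Its tree is thus a search tree for φ_X. Each internal node provides a breakpoint and the value there in constant time.

**Lemma 6.** Let F be nondecreasing and G nonincreasing. Suppose both are right-continuous and piecewise linear, with search trees of heights D_F and D_G. The threshold s* at which F(s) ≥ G(s) becomes true can be found in O(1+D_F+D_G) time. Moreover, from a node of F's tree whose interval contains s*, one can descend k levels toward s* in O(1+k+D_G) time. The same holds with the trees exchanged.

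*Proof.* Take node intervals to be open on the left and closed on the right. In each tree, keep a node whose interval contains s*. Let a and c be the breakpoints at the current nodes of F and G.

If F(a) ≥ G(c), then F ≥ G at max(a,c). Otherwise F < G at min(a,c). In either case we can descend one level in one of the trees.

Once one node is a leaf, the predicate can be decided in constant time at any breakpoint of the other tree. Inside the leaf's interval we evaluate a linear function, and elsewhere the answer is already known. When both nodes are leaves, solve directly. For the second assertion, stop after k descents in F's tree. ∎

In the next two lemmas, F and F_i are the functions of left upper chains, and G_j are those of right upper chains.

**Lemma 7.** If F₁,…,F_m and G₁,…,G_m come from small chains, the crossing of max_i F_i and max_j G_j can be found in O(m(g+log m)) time.

*Proof.* Let s_ij be the crossing argument of F_i and G_j. Each entry of this matrix can be computed in O(g) time by Lemma 6.

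Maintain, in a search tree by value, a set of active entries in distinct rows and columns. Start with the diagonal. While at least two remain, take a smallest entry a = s_ij and a different, largest entry c = s_kl. Compute s_il.

- If s_il ≤ a, deactivate (k,l).
- Otherwise, if s_il ≥ c, deactivate (i,j).
- Otherwise, deactivate both and activate (i,l).

In each case, one row and one column drop out. The row contains an entry at least c, and the column contains an entry at most a. The range of active values never grows. So if w is the last active value, every row has an entry at least w and every column has an entry at most w.

The statement about rows says that for every i, some j has F_i(w) ≤ G_j(w). The statement about columns says that for every j, some i has G_j(w) ≤ F_i(w). Hence the two maxima agree at w. We computed 2m−1 entries and made O(m) search-tree operations. ∎

The skeleton's chains are too long to take part in this many crossing computations, so we treat them separately.

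**Lemma 8.** If F has a tree of height O(λ) and G₁,…,G_m come from small chains, the crossing of F and max_j G_j can be found in O(λ+mg) time. The same holds for one long right chain and m small left chains.

*Proof.* Let s_j be the crossing argument of F and G_j. We want max_j s_j.

Keep the candidate indices in a deque. Candidate j has an integer rank and an interval I_j containing s_j. The interval is either that of a node in F's tree or the singleton {s_j}. We store the values of F at its finite endpoints. Initially every interval is the whole line and every rank is zero.

While at least two candidates remain, let j be the first and k the last. Since s_j ≤ a exactly when F(a) ≥ G_j(a), we can compare s_j with the endpoints of I_k in O(g) time.

1. If s_j ≤ inf I_k, discard j.
2. If s_j > sup I_k, discard k.
3. Otherwise I_k is a node interval containing s_j. From that node, descend g levels toward s_j, in O(g) time by Lemma 6, and let I_j be the interval reached. If a leaf is reached, compute s_j and put I_j = {s_j} instead. Set rank(j) = rank(k)+1 and move j to the back.

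Discards preserve the maximum. Singletons are never refined, so all ranks are O(λ/g).

Adjacent candidates always differ in rank by at most one. Hence the rank of the last candidate is unchanged in case 1, falls by at most one in case 2, and rises by one in case 3. There are m−1 discards, so case 3 occurs O(m+λ/g) times. The total time is O(mg+λ), including a final use of Lemma 6 on the surviving candidate.

For a long right chain we want the minimum crossing argument, and the procedure is symmetric. ∎

**Corollary 9.** Let W be a union of O(h) small chains and O(1) chains of at most N vertices, containing both left and right points. Then β(W) can be computed in O(λ) time.

*Proof.* In the query coordinates, the upper hull of a chain consists of at most two contiguous pieces of it, possibly read backward. Extract these pieces and split them at the y-axis. This takes O(λ+hg) time.

Compute β for each of the following unions, omitting those that lack a side:

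- all small pieces together, by Lemma 7, repeating pieces to equalize the two counts;
- each long piece with all small pieces on the opposite side, by Lemma 8;
- each pair of long pieces on opposite sides, by Lemma 6.

These are O(1) computations, each taking O(λ) time. Every resulting line is at most β(W). One of the unions contains the two points defining β(W), so by (∗) the largest of the lines is β(W). ∎

### 5.2 The query

Start with W = {p₀,q₀} together with the hull vertices of R. Do the following twice:

> Compute β(W). Let d be its upward normal, and add the chains Near(d) to W.

Then return β(W). By Proposition 5 and Corollary 9, this takes O(λ) worst-case time.

We show that the result is β(P). Always W ⊂ conv(P), so β(W) ≤ β(P). Since W only grows, equality persists once it holds.

Let p* and q* be the vertices of conv(P) defining β(P). Suppose a round begins with β(W) < β(P). By (∗), one of p*,q* lies strictly above β(W), and in particular is not in W. The open half-plane above β(W) contains no point of R. By Proposition 5(2), the round adds that vertex to W.

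After two rounds, either equality has already been reached or W contains both p* and q*. In the latter case (∗) again gives equality. A final extreme-point query, normal to β(P), returns the endpoints of the edge. This proves Theorem 1. ∎

## 6. General linear programming

Write the half-planes, in coordinates (s,t), as

t ≥ y_p − s·x_p for p ∈ P, and t ≤ y_q − s·x_q for q ∈ Q.

A point (s,t) is feasible exactly when the line y = sx+t has P on or below it and Q on or above it. Maintain P and Q by Proposition 5, with common epochs. Regard each anchor as a constraint of the same type as its set, and let R now denote all these constraints. They are implied by the input constraints.

Every subproblem below includes a symbolic box [−Ω,Ω]², with comparisons decided for sufficiently large Ω. Ties in the objective are broken lexicographically. Thus opt(W) is a unique point or "infeasible".

A feasible program is unbounded exactly when its optimal value depends on Ω. If only the optimal point depends on Ω, reverse the tie-breaking. If it still does, the optimal set is a line, and any value of Ω gives an optimal point.

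We use the standard basis property of planar linear programs [10]:

> (∗∗) Every constraint set X has a subset B of at most three constraints with opt(B) = opt(X). If W is implied by X and opt(W) is a point satisfying B, then opt(W) = opt(X).

**Lemma 10.** Given three convex polygons of O(N) vertices in search trees, one can optimize over their intersection, or find it empty, in O(λ) time.

*Proof.* First take two polygons, and choose coordinates so that we minimize y and then x. The optimal y is the least height, in their common vertical range, at which each polygon's left boundary is weakly left of the other's right boundary. It therefore suffices to compute the interval {y : α(y) ≤ γ(y)} for a convex function α and a concave function γ.

Apply Lemma 6 to their right derivatives, within the common range, to find the first minimizer y₀ of α−γ. If α(y₀) > γ(y₀), the interval is empty. Otherwise, if the range extends below y₀, let τ be the slope of α just below y₀. For y ≤ y₀, the function γ(y)−τy is nondecreasing and α(y)−τy is nonincreasing. Lemma 6 then finds the lower endpoint. The upper endpoint is symmetric.

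The optimum of a feasible planar program is determined by two constraints. So if three polygons have a common point, their optimum is the worst of the three pairwise optima. Compute that point and test whether it lies in all three. If it does not, or if some pair is disjoint, report infeasibility. ∎

**Lemma 11.** If Z is a multiset of constraints given by O(h) small chains, then opt(R∪Z) can be computed in O(λ) expected time.

*Proof.* Put r = ⌈√λ⌉ and give each member of Z weight one. In each round, draw a sample S of r members independently, with probability proportional to weight.

The two skeletons, read dually and clipped to the box by binary search, give two polygons. The sample gives a third, constructed in O(r log r) time. Compute opt(R∪S) by Lemma 10. Stop if it is infeasible or violates no member of Z. Otherwise, if the violators have at most a 6/r fraction of the total weight, call the round *successful* and multiply their weights by r.

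Among r+1 independent draws, at most three have the property that removing that draw changes the optimum, by (∗∗). By symmetry, the expected weight fraction of the violators is at most 3/(r+1), counting it as zero for an infeasible sample. By Markov's inequality, each round stops or succeeds with probability at least 1/2.

A successful round multiplies the total weight by at most 7. By (∗∗), it also multiplies by r the weight of some member of a fixed basis of R∪Z. After k successful rounds,

r^{k/3} ≤ 7^k |Z|.

Since |Z| = O(λ⁴) = O(r⁸), we get k = O(1) once N exceeds an absolute constant. The expected number of rounds is therefore constant.

The violators in a chain form at most two intervals, found in O(g) time. Weights are consequently constant on each of O(h) intervals throughout. With prefix sums over these intervals, a draw takes O(g) expected time. A round costs O(λ+hg+rg) = O(λ). ∎

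*Proof of Theorem 2.* Start with W = R. Compute opt(W) by Lemma 11, and stop if it is infeasible. Otherwise it represents a line with no anchor of P above it and no anchor of Q below it. Add to W the chains returned by Near for P in the line's upward normal direction, and for Q in the opposite direction. Perform three such rounds, then return opt(W).

Constraints of points that are not hull vertices are redundant. Hence the input has a basis B consisting of at most three hull vertices. By (∗∗) and Proposition 5(2), each round that starts with an incorrect optimum adds a new member of B to W. The final answer is therefore correct. The query makes at most four calls to Lemma 11 and takes O(λ) expected time. ∎

Random bits are used only within a query, so the bound also holds when updates depend on earlier answers.

## 7. Remaining questions

Our update bounds are amortized, and the structure does not store the hull of P explicitly. It does not give O(log n) worst-case updates, and it does not maintain the hull's area or number of vertices. We also leave open whether the queries of Theorem 2 can be made deterministic within the same time.
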